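\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Z{\mathbb{Z}}
\newcommand\Out{\operatorname{Out}}
\newcommand\GL{\operatorname{GL}}
\newcommand\CV{\mathrm{CV}}
\newcommand\FS{\mathrm{FS}}
\newcommand\FF{\mathrm{FF}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cN{\mathcal{N}}
\newcommand\cX{\mathcal{X}}

\begin{document}

\title[Short fully irreducibles and the joint spectral radius]{Short fully irreducible automorphisms and the joint spectral radius on Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
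We show that if a finite subset $S$ of $\Out(F_n)$ generates a group containing a fully irreducible element, then some product of at most $N(n)$ elements of $S$ is already fully irreducible. For such sets we deduce a Bochi-type inequality and a uniform Berger--Wang identity for the Lipschitz metric on Outer space.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that the group generated by a finite set $S$ is known to contain an element of a certain kind. How many generators must be multiplied before such an element appears, and is there a bound that does not depend on $S$? Breuillard and Fujiwara \cite{BrF} study this question by comparing the joint displacement of a set of isometries with the translation lengths of its short products. They treat Gromov hyperbolic spaces, symmetric spaces and Bruhat--Tits buildings, and they propose Outer space as a further case to investigate. That case is the subject of this paper.

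Let $F$ be a free group of rank $n\geq 3$. Outer space $\CV$ consists of the marked metric graphs of volume one with fundamental group $F$. If $|c|_X$ is the length in $X\in\CV$ of a non-trivial conjugacy class $c$, the Lipschitz metric is
$$d(X,X'):=\log\max_c \frac{|c|_{X'}}{|c|_X}.$$
It is not symmetric, and Outer space is not hyperbolic. The group $\Out(F)$ acts by isometries, with $|gc|_{gX}=|c|_X$. Following \cite{BrF}, we attach to a finite set $S\subset\Out(F)$ the quantities
$$L(S,X):=\max_{s\in S}d(sX,X),\qquad L(S):=\inf_X L(S,X),\qquad \ell(S):=\lim_{m\to\infty}\frac1m L(S^m,X),$$
and
$$\lambda_k(S):=\max_{1\leq j\leq k}\frac1j\max_{g\in S^j}\ell(g),\qquad \lambda_\infty(S):=\sup_k\lambda_k(S).$$
Thus $e^{\ell(g)}$ is the stretch factor of $g$, and $e^{\ell(S)}$ is the joint spectral radius of $S$: the fastest rate at which a word can grow when elements of $S$ are applied to it. The triangle inequality gives $\lambda_k(S)\leq\ell(S)\leq\frac1mL(S^m,X)$, and so $\ell(S)\leq L(S)$. We write $S^{\leq N}:=S\cup\dots\cup S^N$. We never assume that $S$ is symmetric.

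\subsection{Short fully irreducible elements}
Call $S$ \emph{strongly irreducible} if no conjugacy class of proper non-trivial free factors has a finite orbit under $\langle S\rangle$. An element $g$ is \emph{fully irreducible} if $\{g\}$ has this property. Handel and Mosher \cite{HM20} proved that $S$ is strongly irreducible if and only if $\langle S\rangle$ contains a fully irreducible element, and Horbez \cite{Ho} gave another proof using random walks. Neither proof bounds the length of this element. Our main result does.

\begin{theorem}[short fully irreducible elements]\label{main}
There is $N=N(n)$ such that for every strongly irreducible finite set $S\subset\Out(F)$, the set $S^{\leq N}$ contains a fully irreducible element.
\end{theorem}

The constant depends neither on the subgroup nor on the number or size of its generators. For mapping class groups, the existence of uniformly short pseudo-Anosov elements was proved by Mangahas \cite{Ma}, in answer to a question of Fujiwara. Her proof uses the Nielsen--Thurston decomposition and subsurface projections. These have only partial analogues in $\Out(F)$ \cite{BF2}, where there are also unipotent elements of non-linear growth.

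\begin{remark}
For fixed $n$, full irreducibility of a single element can be tested in polynomial time \cite{Ka}. By Theorem \ref{main}, one can therefore decide in polynomial time whether a finite set of automorphisms generates a group containing a fully irreducible element.
\end{remark}

\subsection{Bochi inequality and Berger--Wang identity}
For finite sets of matrices, Berger and Wang \cite{BW} proved that $\lambda_\infty(S)=\ell(S)$, and Bochi \cite{Bo} showed that products of bounded length control $L(S)$. For isometries of hyperbolic spaces, the first statement is due to Oreg\'on-Reyes \cite{OR} and the second to Breuillard and Fujiwara. We obtain versions of both on Outer space. They should be compared with the results for symmetric spaces and buildings in \cite[Section 7]{BrF}.

\begin{theorem}[Bochi-type inequality for Outer space]\label{bochi}
There is $N=N(n)$ such that for every strongly irreducible finite set $S\subset\Out(F)$, there is a fully irreducible $g\in S^{\leq N}$ with
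$$\ell(g)\geq L(S).$$
In fact $\ell(g)\geq L(S,X)$ for some marked rose $X$ whose edges have equal lengths.
\end{theorem}

\begin{theorem}[uniform Berger--Wang identity]\label{bw}
For every $\epsilon>0$ there is $k=k(n,\epsilon)$ such that every strongly irreducible finite set $S\subset\Out(F)$ satisfies
$$\lambda_k(S)\geq(1-\epsilon)\ell(S).$$
In particular $\lambda_\infty(S)=\ell(S)$.
\end{theorem}

The stretch factor of a fully irreducible element is at least $2^{1/3n}$. Also, $\Out(F)$ acts properly and transitively on the roses in Theorem \ref{bochi}. Hence:

\begin{corollary}
There is $N=N(n)$ with the following properties.
\begin{enumerate}
\item Every strongly irreducible finite set satisfies $\frac1N\leq\ell(S)\leq L(S)\leq N\ell(S)$.
\item For each $\Lambda$ there are, up to conjugacy, only finitely many strongly irreducible finite sets with $\lambda_N(S)\leq\Lambda$.
\end{enumerate}
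\end{corollary}

Our methods do not cover sets that fail to be strongly irreducible; see Section \ref{questions}.

\subsection{Outline of the proofs}
We start from the Bochi-type inequality for hyperbolic spaces. Here and below, $\tau(g)$ denotes stable translation length in a hyperbolic space.

\begin{theorem}[{\cite[Theorem 1.4]{BrF}}]\label{BrF}
There is an absolute constant $K_0$ such that if $\Sigma$ is a finite set of isometries of a geodesic $\delta$-hyperbolic space $\cX$, with joint minimal displacement $L_\cX(\Sigma)$, then some $g\in\Sigma\cup\Sigma^2$ has $\tau(g)\geq L_\cX(\Sigma)-K_0\delta$.
\end{theorem}

To prove Theorem \ref{main} it is therefore enough to move each vertex of the free factor graph a long way by a short word. The word may depend on the vertex. So we can choose its exponents generically, and no ping-pong is needed.

We do this with a \emph{gauge} for an element $\phi$: a Lipschitz function, defined off a thin set of vertices, which increases by one under $\phi$. Section \ref{gauges} shows that a single short word with a gauge yields a short loxodromic element. We apply this twice. Every non-trivial element of a congruence subgroup has a bounded power with a gauge on the free splitting graph (Section \ref{fs}). Every loxodromic element of that graph has a bounded power with a gauge on the free factor graph (Section \ref{ff}). The second statement is the main difficulty, and it rests on a uniform count of the ways to unfold a free splitting.

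For Theorems \ref{bochi} and \ref{bw}, we show in Section \ref{axes} that two axes which fellow travel in the free factor graph must come close in Outer space. This is related to the contraction theorem of Algom-Kfir \cite{AK}, but the constants here depend only on $n$.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Free factors, splittings and train tracks}\label{prelim}

This section fixes notation and lists the known results that we use. A quantity is \emph{bounded} if it is bounded in terms of $n$ and of any parameters explicitly named. The letter $C$ denotes a bounded constant, which may change from line to line. A \emph{word} in $S$ is a product of elements of $S$, without inverses.

\subsection{Free factor systems}
A free factor system is a possibly empty set $\cA=\{[A_1],\dots,[A_r]\}$ of conjugacy classes of non-trivial subgroups such that $A_1*\dots*A_r$ is a free factor of $F$. It is \emph{proper} if it differs from $\{[F]\}$. It \emph{carries} the elements and subgroups that are conjugate into some $A_i$.

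Systems are partially ordered by carrying, and any family of them has a meet $\wedge$. So every set of conjugacy classes has a \emph{support}, the smallest system carrying it \cite[Section 2.6]{BFH2}. The \emph{complexity} $\sum(2\operatorname{rank}A_i-1)$ is strictly monotone, so a chain of systems has at most $2n$ terms.

Let $\Gamma$ be the kernel of $\Out(F)\to\GL_n(\Z/3)$. A free factor system that is periodic under an element of $\Gamma$ is invariant under it, and so is each of its members \cite[Theorem II.3.1]{HM20}.

\subsection{Splittings and the two hyperbolic graphs}
A \emph{splitting} is a minimal action of $F$ on a simplicial tree, not a point, with trivial edge stabilizers. It has at most $3n$ orbits of natural edges, that is, of edges after vertices of valence two are erased. Its elliptic elements are those carried by its vertex groups, which form a proper system.

The vertices of the free splitting graph $\FS$ are the splittings, and two are adjacent if one collapses to the other. The vertices of the free factor graph $\FF$ are the conjugacy classes of proper non-trivial free factors, and adjacency is inclusion. We use the following facts.
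\begin{itemize}
\item Both graphs are connected and hyperbolic \cite{HM13,BF1}.
\item An element is loxodromic on $\FF$ if and only if it is fully irreducible \cite{BF1}. It is loxodromic on $\FS$ if and only if it has a \emph{filling} attracting lamination, one carried by no proper free factor \cite{HM19}.
\item The natural coarse map $\FS\to\FF$ is coarsely Lipschitz, and it takes each geodesic to within bounded Hausdorff distance of a geodesic \cite{KR}.
\end{itemize}

An oriented edge of a splitting has a \emph{shadow}, the clopen subset of $\partial F$ lying ahead of it. A splitting is determined by the shadows of its edges. A \emph{line} is a pair of distinct points of $\partial F$. It \emph{crosses} an edge if the shadow contains exactly one of the two points. The edges crossed by a line form a geodesic, possibly empty. The line $(c^{-\infty},c^{+\infty})$ crosses the axis of $c$ if $c$ is hyperbolic, and crosses nothing if $c$ is elliptic.

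\subsection{Train tracks}\label{tt}
In this subsection and in Section \ref{tiles}, $F$ may also be replaced by a free factor of rank at least two.

Let $\theta\in\Gamma$ have a filling attracting lamination, and choose a maximal proper $\theta$-invariant system. All powers of $\theta$ are irreducible relative to it. The Bestvina--Handel algorithm for free products \cite{BH,CT,Ly} gives a splitting $Y$ with these vertex groups and at most $3n$ orbits of edges, together with a train track map $f:Y\to Y$ whose transition matrix is primitive. Here $f(gx)=\Theta(g)f(x)$ for a representative $\Theta$ of $\theta$. A path is \emph{legal} if every iterate of $f$ is injective on it, and all edges are legal.

Replacing $\theta$ by a bounded power, we may assume that every entry of the matrix is at least $3$. We then call $\theta$ \emph{standard}. Give $Y$ the Perron--Frobenius metric of covolume one, so that $f$ stretches legal paths by a factor $\rho\geq3$. Every edge has length between $1/\rho$ and $1$.

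A \emph{tile of level $j$} is a translate of $f^j(y)$, where $y$ is an edge. Each tile of level $j+1$ contains three translates of each tile of level $j$. In particular every tile lies on a legal line. We need three well-known properties.

\begin{enumerate}
\item[(T1)] No proper $\theta$-invariant free factor contains an element with legal axis.
\item[(T2)] Let $\sigma$ be a legal segment of length at least $6$, and let $j\geq1$. There is a legal segment of length at least $6$, containing a tile of level $j$, which is crossed by the $\Theta^j$-image of every line crossing $\sigma$.
\item[(T3)] For every basis $x_1,\dots,x_n$ there is $c$ among the $x_i$ and the $x_ix_k$, $i<k$, such that the axis of $\theta^jc$ contains a legal segment of length $6$ for all large $j$.
\end{enumerate}

Property (T1) holds because the iterates of such an element accumulate on the filling lamination. For (T2), the bounded cancellation constant of $f$ is at most $\rho$ (see \cite{BFH1}), so one can take the $f^j$-image of $\sigma$ with a piece of length $2$ removed from each end. For (T3), the limit of $\rho^{-j}|\theta^jc|_Y$ is the length function of a non-trivial action on an $\mathbb R$-tree. By Serre's lemma it is positive on one of the listed elements $c$. Then $|\theta^jc|_Y$ tends to infinity, while the number of illegal turns in $\theta^jc$ does not increase.

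\section{Escape from free factor systems}\label{escape}

Here we prove a version of escape from subvarieties \cite{EMO}, with free factor systems in the role of subvarieties. For $\theta\in\Gamma$, put $\cA^\theta:=\bigwedge_{k\in\Z}\theta^k\cA$.

\begin{lemma}[density lemma]\label{density}
Let $\epsilon>0$, and let $K$ be large enough in terms of $n$ and $\epsilon$. Let $\theta\in\Gamma$ and $c\neq1$. If $\cA$ carries $\theta^kc$ for at least $\epsilon K$ values of $k$ in an interval of $K$ integers, then $\cA^\theta$ carries $c$.
\end{lemma}

\begin{proof}
We induct on the complexity of $\cA$. At least $\epsilon K/2$ of the gaps between consecutive such values of $k$ are at most $4/\epsilon$. So some gap $q$ occurs at least $\epsilon^2K/8$ times, and $\cA':=\cA\wedge\theta^{-q}\cA$ carries $\theta^kc$ for that many values of $k$. If $\cA'\neq\cA$, the induction hypothesis applies to $\cA'$. Otherwise $\cA$ is invariant under $\theta^q$, hence under $\theta$, and the conclusion is clear.
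\end{proof}

\begin{lemma}[escape lemma]\label{esc}
Let $S\subset\Gamma$ be strongly irreducible. Let $c_1,\dots,c_p$ be non-trivial conjugacy classes and $\cA_1,\dots,\cA_p$ proper systems. There is a word $u$ in $S$, of length bounded in terms of $p$, such that for every $i$ the class $uc_i$ is not carried by $\cA_i$.
\end{lemma}

\begin{proof}
Fix $i$, and let $\cB_j$ be the support of $\{c_i\}\cup S^{\leq j}c_i$. Then $\cB_j=\cB_{j+1}$ for some $j\leq2n$. This system is $S$-invariant, so it is $\{[F]\}$. Hence some word of length at most $2n$ takes $c_i$ out of $\cA_i$.

Concatenate these $p$ words to get a sequence of letters $s_1,\dots,s_M$ with $M\leq2np$. Call $(k_1,\dots,k_M)\in\Z^M$ \emph{good for $i$} if $s_1^{k_1}\cdots s_M^{k_M}c_i$ is not carried by $\cA_i$. For each $i$ there is a good vector with entries $0$ and $1$. Replace its entries one at a time by independent uniform elements of $\{1,\dots,K\}$. By Lemma \ref{density}, each replacement turns a good vector into a bad one with probability less than $\epsilon$, because otherwise every value of that entry would be bad. With $\epsilon=1/(4np^2)$, a random vector in $\{1,\dots,K\}^M$ is therefore good for all $i$ with positive probability.
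\end{proof}

\section{Gauges and short loxodromic elements}\label{gauges}

This section gives the criterion that produces our loxodromic elements. Let $\cX$ be $\FS$ or $\FF$.

\begin{definition}
A set $E$ of vertices of $\FS$ is \emph{thin} if some non-trivial element of $F$ is elliptic in all of them. A set $E$ of vertices of $\FF$ is \emph{thin} if there is a list of boundedly many proper systems such that each factor in $E$ is carried by one of them.

A \emph{gauge} for $\phi\in\Gamma$ on $\cX$ is a real function $t$ on the vertices outside a thin $\phi$-invariant set, such that $t(\phi x)=t(x)+1$ and $|t(x)-t(x')|\leq C$ whenever $x,x'$ are adjacent vertices in its domain.
\end{definition}

\begin{proposition}[displacement from a gauge]\label{disp}
Let $S\subset\Gamma$ be strongly irreducible, and suppose that a word $\phi$ of bounded length has a gauge on $\cX$. Then for every $D$ there is $N=N(n,D)$ such that $L_\cX(S^{\leq N})\geq D$. In particular some word of bounded length is loxodromic on $\cX$.
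\end{proposition}

\begin{proof}
We may take $D$ to be an integer. Let $t$ be the gauge, $E$ its thin set and $C_0$ its Lipschitz constant. Fix integers $M>2n(D+1)$ and $K>M(2C_0D+1)$. We consider words
$$g=u_1\phi^{k_1}u_2\phi^{k_2}\cdots u_M\phi^{k_M},\qquad 1\leq k_j\leq K.$$
For each $j$ write $g=g_j\phi^{k_j}h_j$, where $g_j$ is the prefix ending with $u_j$.

\medskip
\noindent\emph{Claim:} The words $u_j$ can be chosen, of length bounded in terms of $D$, so that for every choice of exponents each vertex lies in at most $2n$ of the sets $g_jE$.
\medskip

We choose them in order. Suppose first that $\cX=\FS$, and let $w\neq1$ be elliptic throughout $E$. We require that, for all $k_1,\dots,k_{j-1}$, the class $g_jw$ is not carried by any proper system that is the support of a subset of $\{g_1w,\dots,g_{j-1}w\}$. These are boundedly many conditions on $u_j$, and Lemma \ref{esc} meets them. Now list in order the classes $g_jw$ that are elliptic in a given splitting. The supports of the initial segments of this list are proper and strictly increasing, so the list has at most $2n$ terms.

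Suppose next that $\cX=\FF$, and let $\cN$ be the list of systems that makes $E$ thin. For all $k_1,\dots,k_{j-1}$, pick a non-trivial class in each non-empty meet of systems $g_i\cA$ with $i<j$ and $\cA\in\cN$. We require that none of these classes is carried by any $g_j\cA$ with $\cA\in\cN$. Lemma \ref{esc}, applied to $S^{-1}$, provides $u_j^{-1}$. If a factor is carried by $g_j\cA_j$ for several indices $j$, the successive meets of these systems strictly decrease. So there are at most $2n$ such indices, and the claim is proved.

\medskip
Fix a vertex $x$ and suppose that $d_\cX(x,gx)\leq D$. By the claim and the choice of $M$, a geodesic from $x$ to $gx$ avoids $g_jE$ for some $j$. Translating it by $g_j^{-1}$, we find that $g_j^{-1}x$ and $h_jx$ lie outside $E$ and that
$$|k_j+t(h_jx)-t(g_j^{-1}x)|\leq C_0D.$$
Neither $g_j$ nor $h_j$ depends on $k_j$. So for each $j$ this happens for a proportion at most $(2C_0D+1)/K$ of the exponent vectors. By the choice of $K$, some vector gives $d_\cX(x,gx)\geq D+1$. As $x$ is arbitrary, $L_\cX(S^{\leq N})\geq D$. The last assertion follows from Theorem \ref{BrF}.
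\end{proof}

\section{Tiles and the edges they force}\label{tiles}

Let $\theta$ be standard, with $Y$, $f$ and $\Theta$ as in Section \ref{tt}. We show that a line crossing a tile of high level crosses a prescribed edge in every splitting near $Y$. Filling paths, and their use in bounding translation lengths on $\FS$ from below, come from the work of Handel and Mosher \cite{HMrel}. We give direct proofs of what we need.

An \emph{overlap} of a finite edge path $J$ in a splitting is an element $g\in F$ such that $J$ and $gJ$ share an edge. We say that $J$ \emph{fills} if no proper free factor contains all its overlaps.

A filling segment lifts to a filling segment in any refinement. It meets every orbit of edges: otherwise it maps to a vertex in some collapse, and its overlaps fix that vertex. When the action is free, the \emph{Whitehead graph} of $J$ at a vertex has the directions there as its vertices, and the turns taken by translates of $J$ as its edges. If $J$ fills, these graphs are connected. Indeed a disconnected one would give a refinement with an orbit of edges missed by $J$.

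\begin{lemma}\label{fill}
Every tile of level $n+1$ fills.
\end{lemma}

\begin{proof}
Composing $f$ with an element of $F$, we may assume that $y\subset f(y)$ for some edge $y$. Let $A_j$ be the smallest free factor containing the overlaps of $f^j(y)$. Then $A_j\leq A_{j+1}$ and $\Theta(A_j)\leq A_{j+1}$. The path $f(y)$ crosses some orbit of edges twice in the same direction, so $A_1$ contains an element with legal axis. For some $j\leq n$ we have $A_j=A_{j+1}$. This factor is $\Theta$-invariant, so it equals $F$ by (T1). Hence $f^n(y)$ fills, and every tile of level $n+1$ contains a translate of it.
\end{proof}

A segment $\sigma\subset Y$ \emph{forces} a segment $J$ of a splitting $T$ if every line crossing $\sigma$ crosses $J$. It \emph{forces $T$} if it forces some edge of $T$.

\begin{lemma}[forcing lemma]\label{force}
Suppose that all tiles of level $j$ force $T$. Then every tile of level $j+n+1$ forces a filling segment of $T$, and forces every splitting adjacent to $T$. Consequently the tiles of level $(n+1)D$ force every splitting within distance $D$ of $Y$.
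\end{lemma}

\begin{proof}
For each edge $y$ of $Y$, choose an edge $e(y)$ of $T$ forced by $f^j(y)$. Since $F$ acts freely on edges, we can arrange that
\begin{equation}\label{equiv}
e(gy)=\Theta^j(g)e(y).
\end{equation}
Let $\sigma$ be a tile of level $n+1$. A line crossing $f^j(\sigma)$ crosses all the edges $e(y)$ with $y\subset\sigma$, and hence the segment $J$ that they span. If $g$ is an overlap of $\sigma$, then $\Theta^j(g)$ is an overlap of $J$. So $J$ fills by Lemma \ref{fill}. It therefore has an edge that survives in any given collapse of $T$, and all its edges survive in any refinement.
\end{proof}

\section{A gauge on the free splitting graph}\label{fs}

We now construct the first of our two gauges. In the polynomial case it is a twisting number in the spirit of Clay and Pettet \cite{CP}. In the exponential case we restrict splittings to a free factor, as in \cite{BF2}.

\begin{proposition}\label{gaugeFS}
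Every non-trivial $\phi\in\Gamma$ has a bounded positive power with a gauge on $\FS$.
\end{proposition}

\begin{proof}
Let $A$ be a minimal $\phi$-invariant free factor, possibly $F$ itself, on which $\phi$ induces a non-trivial outer automorphism. Its rank is at least two.

\medskip
\noindent\emph{Case 1: $\phi|_A$ grows exponentially.} The support of an attracting lamination of $\phi|_A$ is invariant, so it is $A$ by minimality. Passing to a bounded power, we may assume that $\theta:=\phi|_A$ is standard. For a splitting $T$ of $A$, put
$$t(T):=\inf\{j\in\Z\ ;\ \text{all tiles of level $3$ force }\theta^{-j}T\}.$$
Then $t(\theta T)=t(T)+1$. Tiles of level $3$ have length at least $9$. If they force a splitting, then the tiles of level $n+4$ force each neighbor $T'$ of it, and by (T2) the tiles of level $3$ force $\theta^{-n-4}T'$. So $t$ changes by at most $n+4$ along an edge.

Since $t(Y)\leq0$, we have $t<+\infty$ everywhere. Let $c$ be given by (T3), and let $T$ be a splitting in which $c$ is elliptic. For all large $j$, the class $\theta^jc$ crosses a tile of level $3$ and is elliptic in $\theta^jT$. Hence $t(T)>-\infty$, and $t$ is finite everywhere.

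The splittings of $F$ in which $A$ is elliptic form a thin invariant set. Every other splitting has a minimal $A$-subtree, and adjacent splittings have adjacent or equal subtrees. Evaluating $t$ on this subtree gives the gauge.

\medskip
\noindent\emph{Case 2: $\phi|_A$ grows polynomially.} We first find a representative $\Phi$ of $\phi$ and elements $w,z,z'$, with neither $z$ nor $z'$ commuting with $w$, such that
\begin{equation}\label{twist}
\Phi(w)=w,\qquad\Phi(z)=z,\qquad\Phi(z')=wz'w^{-1}.
\end{equation}
Since $\phi\in\Gamma$, the restriction $\phi|_A$ is unipotent and has an upper triangular representative \cite[Sections 5.1 and 5.7]{BFH2}. Its top edge gives an invariant splitting of $A$ with one orbit of edges. By minimality, $\phi$ is trivial on the vertex groups.

If $A=A_1*A_2$, then some $\Phi$ acts on each $A_i$ as conjugation by an element $a_i\in A_i$, where we take $a_i=1$ if $A_i$ is cyclic. Say $w:=a_1\neq1$. Take for $z$ a non-trivial element of $A_2$ commuting with $a_2$, and for $z'$ an element of $A_1$ not commuting with $w$.

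If $A=A_1*\langle x\rangle$, then some $\Phi$ is the identity on $A_1$ and sends $x$ to $a_1xa_2$ with $a_i\in A_1$. Inverting $x$ if necessary, we may assume that $w:=a_1\neq1$, and that $a_2=1$ if $A_1$ is cyclic. Take $z'=xax^{-1}$, where $a\in A_1$ is non-trivial and commutes with $a_2$. Take for $z$ an element of $A_1$ not commuting with $w$, or $x^{-1}wx$ if $A_1$ is cyclic. This proves \eqref{twist}.

The splittings in which $w$ is elliptic form a thin invariant set. In any other splitting $T$, parametrize the axis of $w$ so that $w$ translates by $1$. Let $t(T)$ be the position of the projection of $z^{+\infty}$ to this axis, minus the position of the projection of $(z')^{+\infty}$. By \eqref{twist}, $t(\phi T)=t(T)+1$. A collapse induces a monotone map between the axes that commutes with unit translation, so it changes $t$ by at most $1$.
\end{proof}

\section{Counting unfoldings, and a gauge on the free factor graph}\label{ff}

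In this section we construct the second gauge and prove Theorem \ref{main}. Let $\theta$ be standard. For a non-trivial class $c$ and a proper free factor $B$, put
$$t(c):=\inf\{j\in\Z\ ;\ \text{the axis of $\theta^jc$ in $Y$ contains a legal segment of length }6\}$$
and $t(B):=\inf_{c\in B}t(c)$. This is modeled on the projection to a folding path in \cite{BF1}. We have $t(\theta B)=t(B)-1$. By (T2), the condition in the definition persists as $j$ increases, and if $t(c)\leq-j<0$ then $c$ crosses a tile of level $j$. Since $B$ is elliptic in some splitting, Lemma \ref{force} shows that $t(B)>-\infty$.

The function $t$ can jump, even to $+\infty$, on passing from a factor to a smaller one. The next proposition confines these jumps to a thin set.

\begin{proposition}[a bounded list of exceptions]\label{list}
There are a bounded integer $R$ and a list $\cN$ of boundedly many proper systems, depending on $\theta$, with the following property. If $B$ is a proper free factor with $t(B)\leq-R$, then every $c\in B$ with $t(c)>0$ is carried by a member of $\cN$.
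\end{proposition}

\subsection{Splitting one edge in two}
From now on splittings may have vertices of valence two. Let $T$ be a splitting, $J\subset T$ a filling segment, and $y$ an oriented edge ending at a vertex $v$. Orient the other edges at $v$ away from $v$. A clopen subset $Z$ of the shadow of $y$ is \emph{admissible} if
\begin{itemize}
\item the shadow of each other edge at $v$ is either inside $Z$ or disjoint from it, and
\item the same alternative holds for any two of these edges that are consecutive in a translate of $J$.
\end{itemize}
The vertex $v$ may have infinite valence, and $J$ may be arbitrarily long. Nevertheless:

\begin{lemma}\label{admissible}
For each $y$ there are at most $2^{2n}$ admissible sets.
\end{lemma}

\begin{proof}
Among the refinements $\hat T$ of $T$ on which $F$ acts freely, choose one in which the lift $\hat J$ of $J$ has the fewest edges. Call the edges that come from $T$ \emph{old}, and the others \emph{new}. The path $\hat J$ begins and ends with old edges, and its Whitehead graphs are connected.

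No new edge $e$ is a cut vertex of one of these graphs. Otherwise the other directions at that vertex split into non-empty sets $P_1$ and $P_2$ with no turn between them. If $e$ projects to a loop, label the sets so that its other end is in $P_1$. Slide the directions of $P_2$ equivariantly along $e$. The result is again a refinement of $T$. Each turn between $P_2$ and $e$ now saves an edge, and no turn costs more than before. There is such a turn by connectedness, which contradicts the choice of $\hat T$.

Let $Z$ be admissible, and let $x$ be the endpoint of $y$ in $\hat T$. Consider the edges lying ahead of $y$, oriented away from $x$. Call such an edge \emph{mixed} if its shadow meets both $Z$ and the complement of $Z$. There are finitely many mixed edges, since $Z$ is clopen. By the first condition, they all lie in the subtree that collapses to $v$.

Suppose there is one, and let $e$ be a mixed edge farthest from $x$. The other directions at its terminal vertex are not mixed. Some of them lead into $Z$ and some do not. Since $e$ is not a cut vertex, a translate of $\hat J$ turns there between directions of the two kinds. Follow this translate both ways until it first meets old edges. These are two edges at $v$, different from $y$, which violate the second condition.

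So no edge is mixed, and $Z$ is a union of shadows of directions at $x$. There are at most $2n$ such directions.
\end{proof}

\subsection{Proof of Proposition \ref{list}}
Choose an orbit of edges of $Y$ of length at least $1/3n$, and let $T_1$ be obtained by collapsing all other edges. Put $m:=54n^2$. By Lemma \ref{force} there is a tile $\sigma$ of bounded level that forces a filling segment in every splitting $T$ within distance $2m$ of $Y$. Fix such a segment $J(T)$ for each $T$. Let $\sigma^+$ be a tile of bounded level containing $2m+1$ translates of $\sigma$. Choose $R$ so that every class $b$ with $t(b)\leq-R$ crosses a translate of $\sigma^+$.

\medskip
\noindent\emph{Step 1: the list.} Say that a splitting $T'$ is an \emph{unfolding} of $T$ if it is obtained by replacing the orbit of one edge $y$ by two orbits of edges, whose shadows are an admissible set for $J(T)$ and its complement in the shadow of $y$. Then $T'$ folds onto $T$, and the two are at distance at most $2$ in $\FS$. By Lemma \ref{admissible}, at most $(2m\cdot2^{2n})^m$ splittings arise from $T_1$ by $m-1$ successive unfoldings. Let $\cN$ consist of the vertex systems of all their collapses to a single orbit of edges.

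\medskip
\noindent\emph{Step 2: unfolding along $B$.} Let $B$ and $c$ be as in the statement, and pick $b\in B$ with $t(b)\leq-R$. We claim that one of the splittings $T$ counted in Step 1 has the property that the composite fold $p:T\to T_1$ is injective on the axis of $b$, and on the axis of $c$ if $c$ is hyperbolic in $T$.

Blow up $T_1/F$ to a finite marked graph $G$ without vertices of valence one, and call the edge coming from $T_1$ \emph{thick}. Represent $b$ and $c$ by immersed loops. They lie in a common proper free factor, so by Whitehead's lemma \cite{St} their joint Whitehead graph at some vertex $x$ is disconnected or has a cut vertex. (The lemma is usually stated for roses. The general case follows because collapsing a non-loop edge preserves the property that all Whitehead graphs are connected and have no cut vertex.)

Suppose that a direction $e$ at $x$ is a cut vertex. It separates the other directions into non-empty sets $P_1$ and $P_2$. Split $x$ into two vertices, which receive $P_1$ and $P_2$, and give each its own copy of $e$. Both copies are thick if $e$ is. The new graph has one more edge and folds onto the old one, and the loops $b$ and $c$ lift to it with unchanged combinatorial lengths. Repeat this operation until there are $m$ thick edges.

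At each stage, let $T$ be the splitting obtained by collapsing the edges that are not thick. As long as there are at most $m$ thick edges, $T$ is within distance $2m$ of $Y$. So the axis of a conjugate of $b$ contains $J(T)$. This has three consequences.
\begin{itemize}
\item The Whitehead graphs are connected, so the operation can be repeated.
\item The loop $b$ crosses every edge. Its length is fixed, so the process cannot go on forever, and it does reach $m$ thick edges.
\item When a thick edge is split, $T$ is replaced by an unfolding of $T$, the admissible set being the union of the shadows of $P_1$.
\end{itemize}
Splitting any other edge leaves $T$ unchanged. The claim follows.

\medskip
\noindent\emph{Step 3: a long natural edge.} The final splitting $T$ has $m$ orbits of edges, so it has a natural edge $I$ made of at least $18n$ edges. The tile $\sigma^+$ forces a segment $J^+$ of $T$ containing $2m+1$ translates of $I$. Since $J^+$ lies on the axis of a conjugate of $b$, the map $p$ is injective on it.

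Take a legal line through $\sigma^+$. It crosses $J^+$. If a line crosses a segment on which a single fold is injective, then it crosses the image of that segment, except perhaps for the two end edges. So in $T_1$ our line crosses all of $p(J^+)$ except for at most $m$ edges at each end. In particular it crosses a translate of $p(I)$. The edges of $p(I)$ therefore span a legal segment of $Y$, of length at least $18n/3n=6$.

If the axis of $c$ crossed a translate of $I$, then $c$ would cross a translate of this segment, and we would have $t(c)\leq0$. Hence $c$ is elliptic in the collapse of $T$ to the orbit of an edge of $I$, and so it is carried by a member of $\cN$. \qed

\subsection{The gauge}

\begin{proposition}\label{gaugeFF}
Let $E$ be the set of proper free factors that are carried by $\cA^\theta$ for some $\cA\in\cN$. Then $-t$, restricted to the complement of $E$, is a gauge for $\theta$ on $\FF$. If $\theta$ is fully irreducible, then $E$ is empty.
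\end{proposition}

\begin{proof}
The set $E$ is thin and invariant, and the last assertion is clear. Let $K$ be given by Lemma \ref{density} for $\epsilon=1/|\cN|$. Call a class \emph{ordinary} if it is carried by no $\cA^\theta$ with $\cA\in\cN$. We claim that
\begin{equation}\label{jump}
t(c)\leq t(B)+R+K
\end{equation}
whenever $c$ is ordinary and lies in a proper free factor $B$. Otherwise $t(B)$ is finite, and Proposition \ref{list} applies to $\theta^kc\in\theta^kB$ for $t(B)+R\leq k\leq t(B)+R+K$. Some member of $\cN$ then carries $\theta^kc$ for a proportion $\epsilon$ of these $k$, and Lemma \ref{density} shows that $c$ is not ordinary.

Let $B\notin E$. Then $B$ contains an ordinary primitive element $c$. This is clear if $B$ is cyclic. Otherwise each $\cA^\theta$ induces a proper system of $B$, and by Lemma \ref{density} most iterates of a primitive element under a fully irreducible automorphism of $B$, trivial on homology mod $3$, avoid all these systems.

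Extend $c$ to a basis of $F$, and let $b$ be given by (T3) for this basis. Then $\langle b,c\rangle$ is a free factor of rank at most $2<n$, and $t(b)<\infty$. By \eqref{jump}, $t(c)<\infty$, so $t(B)$ is finite. Finally, if $B<B'$ and $B'$ is proper, then \eqref{jump} gives
$$t(B')\leq t(B)\leq t(c)\leq t(B')+R+K.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first reduce to subsets of $\Gamma$. For each $q$ in the image of $\langle S\rangle$ in $\GL_n(\Z/3)$, choose words $u_q$ and $v_q$ of bounded length with images $q$ and $q^{-1}$, both empty if $q=1$. The group $\langle S\rangle\cap\Gamma$ is generated by the Schreier generators
$$u_qsu_{qs}^{-1}=(u_qsv_{qs})(u_{qs}v_{qs})^{-1}.$$
So it is generated by words of bounded length, and these form a strongly irreducible subset of $\Gamma$. We may thus assume that $S\subset\Gamma$.

Some element of $S$ is non-trivial. By Propositions \ref{gaugeFS} and \ref{disp}, some word of bounded length is loxodromic on $\FS$. It has a filling lamination, so a bounded power of it is standard. By Propositions \ref{gaugeFF} and \ref{disp},
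\begin{equation}\label{big}
\text{for every $D$ there is $N=N(n,D)$ with }L_\FF(S^{\leq N})\geq D,
\end{equation}
and some word of bounded length is loxodromic on $\FF$. This word is fully irreducible.
\end{proof}

\section{Axes that fellow travel}\label{axes}

Next we transfer information from $\FF$ to the Lipschitz metric. A point of $\CV$ is a splitting, and its proper subgraphs determine a set of bounded diameter in $\FF$. This gives a coarse meaning to $d_\FS$ and $d_\FF$ on $\CV$. From now on $\tau$ refers to $\FF$. Put $d^s(X,X'):=d(X,X')+d(X',X)$.

The Lipschitz metric is quasi-symmetric on the thick part of $\CV$ \cite{HM07,AKB}. A graph whose loops all have length at least $e^{-\eta}$ is within $d^s$-distance $\eta+C$ of the same graph with equal edge lengths. Hence
\begin{equation}\label{qs}
d^s(X,X')\leq C\big(d(X,X')+\eta+1\big)
\end{equation}
whenever all loops in $X$ and $X'$ have length at least $e^{-\eta}$.

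A fully irreducible element $h$ has an \emph{axis} in $\CV$, obtained by folding a train track map. It is an $h$-invariant directed geodesic, and $d(hZ,Z)=\ell(h)$ at each of its points. It projects to an unparametrized quasi-geodesic, with bounded constants, in both $\FS$ and $\FF$; see \cite[Appendix]{BF2} and \cite{BF1}.

Let $\theta$ be standard and fully irreducible. Then $Y$ is a point of $\CV$ on its axis, $\ell(\theta)=\log\rho\geq1$, and all edges of $Y$ have length at least $1/\rho$. By \eqref{qs}, $d^s(Y,\theta Y)\leq C\ell(\theta)$.

\begin{lemma}\label{anchor}
For every $D$ there are $j$ and $R_0$, bounded in terms of $D$, with the following property. If $R\geq R_0$, and $X,Z\in\CV$ satisfy $d_\FS(Z,Y)\leq D$ and $d_\FS(X,\theta^RY)\leq D$, then
$$d(\theta^jY,Z)\leq d(X,Z)+\ell(\theta)+\log4n.$$
\end{lemma}

\begin{proof}
Choose $j$ so that the tiles of level $j$ force $Z$. Let $e(y)$, $\sigma$ and $J\subset Z$ be as in the proof of Lemma \ref{force}.

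The maximal stretch from $Y$ to any point of $\CV$ is attained on one of finitely many loops, each lying in a subgraph of rank at most two \cite{FM}. One of them is stretched by $\rho^k$ under $\theta^k$ for infinitely many $k$, so it is legal. Thus the function $t$ of Section \ref{ff} is at most $0$ on some factor near $Y$. It is Lipschitz on all of $\FF$ by Proposition \ref{gaugeFF}.

Let $b,b'$ be two distinct embedded loops of $X$. It follows that $t(b)$ and $t(b')$ are at most $C(D+1)-R$. For large $R$ we may therefore conjugate $b$ and $b'$ so that both cross $f^j(\sigma)$. Their axes in the universal cover of $Z$ then both contain $J$. Since $b$ and $b'$ do not commute and the action is free, the length of $J$ is at most
$$|b|_Z+|b'|_Z\leq2e^{d(X,Z)}.$$
The Whitehead graphs of $\sigma$ are connected and have at most $2n$ vertices. So for any adjacent edges $y,y'$ of $Y$, the midpoints of $e(y)$ and $e(y')$ are at most $4ne^{d(X,Z)}$ apart. A loop $c$ in $Y$ has at most $\rho|c|_Y$ edges, and \eqref{equiv} gives $|\theta^jc|_Z\leq4n\rho\,e^{d(X,Z)}|c|_Y$.
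\end{proof}

\begin{proposition}\label{close}
Assume that $\tau(\theta)\geq1$. For every $D$ there is $C=C(n,D)$ with the following property. Let $p\geq C$, and consider a segment of length $\Lambda$ in an axis of any fully irreducible element. Suppose that its endpoints, in either order, are within distance $D$ in $\FF$ of $Y$ and of $\theta^pY$. Then it contains a point $Z$ with
$$d^s(Z,Y)\leq C\Big(\frac\Lambda p+p\,\ell(\theta)\Big).$$
\end{proposition}

\begin{proof}
Consider the geodesic quadrilateral in $\FS$ whose vertices are $Y$, $\theta^pY$ and the two endpoints. For $0\leq i\leq p$, the point $\theta^iY$ is boundedly close to the side $[Y,\theta^pY]$, hence to one of the other three sides. The two sides that join one axis to the other have images of diameter at most $C$ in $\FF$. So for $C\leq i\leq p-C$, the point $\theta^iY$ is boundedly close in $\FS$ to a point $X_i$ of the segment.

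Fix a large bounded integer $R$. The points $X_i$ with $i$ divisible by $R$ occur in monotone order along the segment. So for some $i$, the part between $X_{i-R}$ and $X_{i+2R}$ has length $\eta\leq C\Lambda/p$.

Let $W$ be $X_i$ or $X_{i+R}$. It is followed on the axis, within distance $\eta$, by a point $W'$ that is far from it in $\FF$. The shortest loop of $W$ is embedded, so it cannot lie in a proper subgraph of $W'$. Its length in $W'$ is therefore at least $1/3n$, and its length in $W$ is at least $e^{-\eta}/3n$.

By \eqref{qs}, $d^s(X_i,X_{i+R})\leq C(\eta+1)$. Lemma \ref{anchor}, translated by $\theta^i$, now gives $d(\theta^{i+j}Y,X_i)\leq C(\eta+\ell(\theta))$. Another application of \eqref{qs} shows that $Z=X_i$ works.
\end{proof}

\section{The Bochi inequality and the Berger--Wang identity}\label{proofs}

This section proves Theorems \ref{bochi} and \ref{bw}. Let $S$ be strongly irreducible. As in the work of Abels, Margulis and Soifer on matrices \cite{AMS}, we multiply a given word by short words to bring it into good position.

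\subsection{Choice of a base point}
By \eqref{big} there is a bounded $N_0$ such that $L:=L_\FF(S^{\leq N_0})$ is much larger than the hyperbolicity constant of $\FF$. Let $o$ be a point that $S^{\leq N_0}$ moves by at most $L+1$. Theorem \ref{BrF} gives a word of length at most $2N_0$ with translation length at least $L/2$. Let $\theta\in\Gamma$ be a standard bounded power of it, and put $\tau:=\tau(\theta)\geq1$.

Since $d_\FF(o,\theta o)\leq C\tau$, the point $o$ is within $C\tau$ of the image of the axis of $\theta$. Replacing $Y$ by some $\theta^iY$, we obtain
\begin{equation}\label{step}
d_\FF(Y,sY)\leq C\tau\quad\text{for all }s\in S.
\end{equation}
Let $\xi^\pm\in\partial\FF$ be the limits of $\theta^{\pm i}Y$. We write $\langle\cdot,\cdot\rangle$ for the Gromov product in $\FF$ based at $Y$, \emph{divided by $\tau$}. The word \emph{near} means within bounded distance in $\FF$. In the rest of this section, bounded quantities depend on $n$ alone.

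Say that $h$ \emph{follows $\theta$ on $[j,j+p]$} if $\tau(h)\geq p\tau$ and the axis of $h$ passes near $\theta^jY$ and near $\theta^{j+p}Y$.

\begin{lemma}[closing lemma]\label{closing}
If $p\geq C$ and $h$ follows $\theta$ on $[j,j+p]$, then
$$d(hY,Y)\leq\Big(1+\frac Cp\Big)\ell(h)+C(p+|j|)\,\ell(\theta).$$
\end{lemma}

\begin{proof}
Since $\tau(h)\geq p\tau$, the relevant segment of the axis of $h$ covers boundedly many periods, so its length is at most $C\ell(h)$. Let $Z$ be given by Proposition \ref{close}, translated by $\theta^j$. Then $d(hY,Y)\leq\ell(h)+d^s(Z,Y)$.
\end{proof}

Call $g\in\Out(F)$ \emph{$q$-straight} if $\langle\xi^-,g\xi^+\rangle$, $\langle\xi^-,gY\rangle$ and $\langle g^{-1}Y,\xi^+\rangle$ are all at most $q$.

\begin{lemma}\label{straight}
If $g$ is $q$-straight, $p\geq1$ and $r\geq C(p+q)$, then $h=\theta^rg\theta^r$ follows $\theta$ on $[0,p]$.
\end{lemma}

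\begin{proof}
Apply tree approximation to $\xi^-$, $Y$, $gY$ and $g\xi^+$. It shows that a geodesic from $\theta^{-r}Y$ to $g\theta^rY$ passes first near the points $\theta^{-i}Y$ and then near the points $g\theta^iY$, for $2q+C\leq i\leq r$. So $[Y,hY]$ begins along the ray to $\xi^+$, and $[Y,h^{-1}Y]$ begins along the ray to $\xi^-$, each for a length at least $(r-2q-C)\tau$. The geodesics $[h^iY,h^{i+1}Y]$ are thus long, and consecutive ones meet with bounded backtracking. The local-to-global principle in hyperbolic spaces gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{bochi}}
Fix a bounded $p$ for which Proposition \ref{close} and Lemma \ref{closing} apply, and a bounded integer $q$ much larger than $p$. Let $s\in S$. By \eqref{step}, $\langle\xi^-,sY\rangle$ and $\langle s^{-1}Y,\xi^+\rangle$ are at most $q$.

If also $\langle\xi^-,s\xi^+\rangle\leq q$, then $s$ is $q$-straight. For a bounded $r$, the word $h=\theta^rs\theta^r$ is fully irreducible, and Lemmas \ref{straight} and \ref{closing} give
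$$d(sY,Y)\leq d(hY,Y)+2r\,d^s(\theta Y,Y)\leq C\big(\ell(h)+\ell(\theta)\big).$$

Otherwise, consider the $s$-translate of the axis of $\theta$. Its segment from $s\theta^{2q}Y$ to $sY$ has length $2q\,\ell(\theta)$, and it passes near $\theta^{-j}Y$ and $\theta^{-j+p}Y$ for some bounded $j$. By Proposition \ref{close}, it contains a point $Z$ with $d^s(Z,Y)\leq C\ell(\theta)$. Going from $sY$ to $s\theta^{2q}Y$, then to $Z$, then to $Y$, we get $d(sY,Y)\leq C\ell(\theta)$.

In both cases, $d(sY,Y)\leq C\ell(g_0)$, where $g_0$ has the largest stretch factor among $\theta$ and the words $h$. The graph $Y$ is within $d^s$-distance $C\ell(\theta)$ of a rose $X$ with equal edge lengths, so $L(S,X)\leq C\ell(g_0)$. A bounded power of $g_0$ is the required element $g$. \qed

\subsection{Proof of Theorem \ref{bw}}
Write $\lambda$ for $\lambda_k(S)$, where $k$ is large in terms of $n$ and $\epsilon\leq1$. A word $h$ of length $|h|\leq k$ has $\ell(h)\leq|h|\lambda$. So the previous proof and \eqref{qs} give
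$$\ell(\theta)\leq C\lambda\quad\text{and}\quad d^s(sY,Y)\leq C\lambda\ \text{ for all }s\in S.$$
Choose $p$ so that the factor $1+C/p$ in Lemma \ref{closing} is at most $1+\epsilon$. Then choose $m$ large in terms of $p$ and $\epsilon$, and $Q$ much larger than $m$. We show that $\ell(S)\leq(1+2\epsilon)\lambda$, which suffices.

\medskip
\noindent\emph{Case 1: there are $u,v\in S$ with $\langle u\xi^+,\xi^+\rangle\leq Q$ and $\langle v^{-1}\xi^-,\xi^-\rangle\leq Q$.}

We claim that for every $g$ there are $a\in\{1,v\}$ and $b\in\{1,u\}$ such that $agb$ is $CQ$-straight. By \eqref{step}, it is enough to bound
$$\langle a^{-1}\xi^-,gb\xi^+\rangle,\qquad\langle a^{-1}\xi^-,gY\rangle,\qquad\langle g^{-1}Y,b\xi^+\rangle.$$
If $d_\FF(Y,gY)\geq3Q\tau$, choose $a$ and $b$ so that the last two products are at most $Q+C$. The first is then at most $Q+C$ as well. If $d_\FF(Y,gY)<3Q\tau$, the last two are at most $3Q+C$ for every choice. Moreover $\langle g\xi^+,gu\xi^+\rangle\leq4Q+C$, so one of the two choices of $b$ bounds the first. This proves the claim.

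Apply Lemmas \ref{straight} and \ref{closing} to $h=\theta^ragb\theta^r$, where $r\leq CQ$. For $g\in S^M$ and $k\geq M+CQ$, this gives
$$d(gY,Y)\leq\big((1+\epsilon)M+CQ\big)\lambda.$$
Taking $M\geq CQ/\epsilon$, we obtain $\ell(S)\leq(1+2\epsilon)\lambda$.

\medskip
\noindent\emph{Case 2: there is $\xi\in\{\xi^+,\xi^-\}$ with $\langle s\xi,\xi\rangle\geq Q-C$ for all $s\in S$.}

By \eqref{step}, this holds whenever Case 1 fails. Every word $w$ of length at most $m$ then satisfies $\langle w\xi,\xi\rangle\geq Q-Cm$. Let $y_j=\theta^{\pm j}Y$ be the orbit points that converge to $\xi$, and put $z:=y_{\lfloor Q/2\rfloor}$.

Let $g=s_1\cdots s_m\in S^m$ and $x_i:=s_1\cdots s_iY$. The ray from $x_i$ to $s_1\cdots s_i\xi$ passes near $z$. Choose $i\in\{0,\dots,m\}$ so that $x_i$ is closest to $z$, and write $g=g_1g_2$ with $g_1=s_1\cdots s_i$.

By hyperbolicity and \eqref{step}, any geodesic $[x_l,x_i]$ stays within $C\tau\log m$ of $\{x_0,\dots,x_m\}$. Its distance to $z$ is therefore at least $d_\FF(x_i,z)-C\tau\log m$. So the center of the triangle $x_l,x_i,z$ is within $C\tau\log m$ of $x_i$. Hence $[x_l,z]$ passes near $g_1y_j$ for all $j$ with
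$$C\log m\leq j\leq Q/4.$$
Take $l=0$ and $l=m$. We find that each of $g_1$ and $g_2^{-1}$ maps this range of points $y_j$ near the axis of $\theta$. It preserves their direction, and shifts them by at most $Cm\tau$.

Put $h_1=\theta^{r_1}g_1$ and $h_2=g_2\theta^{r_2}$, with $r_1,r_2\in\{0,4p\}$ chosen so that the shifts of $h_1$ and $h_2^{-1}$ are at least $2p\tau$ in absolute value. These shifts are much smaller than the length of the range. So the translates of the range under powers of $h_1$ form a quasi-geodesic, and the same is true for $h_2$. Thus $h_1$ and $h_2$ follow $\theta$ on an interval $[j,j+p]$ with $|j|\leq p+C\log m$.

The words $h_1$ and $h_2$ have total length at most $m+Cp$. Lemma \ref{closing} gives
$$d(gY,Y)\leq d(g_1Y,Y)+d(g_2Y,Y)\leq\big((1+\epsilon)m+C(p+\log m)\big)\lambda.$$
For large $m$ this is at most $(1+2\epsilon)m\lambda$, and again $\ell(S)\leq(1+2\epsilon)\lambda$. \qed

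\section{Questions}\label{questions}

\noindent{\bf 1.} Does the Berger--Wang identity hold for every finite subset of $\Out(F)$? Is there a version of Theorem \ref{main} relative to an invariant free factor system? Our proof stops at Proposition \ref{gaugeFS}. The element $w$ in \eqref{twist} may be carried by the invariant system, and the gauge is then undefined on the whole relative splitting graph.

\bigskip
\noindent{\bf 2.} Can the multiplicative error in Theorem \ref{bw} be made additive, so that $\lambda_k(S)\geq\ell(S)-C$ with $k$ and $C$ depending only on $n$?

\bigskip
\noindent{\bf 3.} Suppose that $S$ is strongly irreducible and that no non-trivial conjugacy class has a finite orbit under $\langle S\rangle$. Is there a word of bounded length that is fully irreducible and has a hyperbolic mapping torus?

\bigskip
\noindent{\bf 4.} How fast does the best constant $N(n)$ in Theorem \ref{main} grow? The bound obtained from Lemma \ref{density} is very large. Is there a polynomial one?

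\end{document}
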